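\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sI}{\mathsf I}
\newcommand{\sB}{\mathsf B}
\newcommand{\sN}{\mathsf N}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Var}{Var}
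\DeclareMathOperator{\tr}{tr}

\title{Outlier-Robust Clustering of Gaussian Mixtures\\ with Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that clusters an $\eps$-corrupted sample from any mixture of $k$ Gaussians in $\R^d$ and misclassifies an $O(\eps+\opt)+\eta$ fraction of the points, where $\opt$ is the Bayes error of the mixture. The hidden constant is absolute, and nothing is assumed about the weights, the separation or $\eps$. The running time is $d^{k^2\polylog(k/\eta)}\cdot 2^{\poly(k,\log(1/\eta))}$.

We also show that statistical query algorithms with this guarantee have complexity $d^{\Omega(k^2+k\sqrt{\log(1/\eta)})}$. Our exponent is therefore optimal up to the polylogarithmic factor, and it must grow with $1/\eta$ even for $k=2$.

The main new ingredient is a peeling procedure. It exposes light, thin components hidden inside heavy ones, even when the adversary may delete many times more points than such a component contains.
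\end{abstract}

\section{Introduction}

Learning Gaussian mixtures in the presence of outliers has been a guiding problem of algorithmic robust statistics since \cite{DKK16,LRV16}. Bakshi and Kothari \cite{BK20}, and independently Diakonikolas, Hopkins, Kane and Karmalkar \cite{DHKK20}, gave the first robust algorithms for clustering $k$ components with arbitrary covariances. The main theorem of \cite{BK20} concerns equal weights and pairwise total variation (TV) distance $1-\exp(-\poly(k/\eta))$. In time $d^{\poly(k/\eta)}$, it recovers each cluster up to a $k^{O(k)}(\eps+\eta)$ fraction of its points. That paper leaves open whether the error can be made optimal at no extra cost. It also suggests that general weights could be handled at a cost exponential in $1/w_{\min}$.

In this paper we remove the assumptions on the separation, the weights and the fraction of outliers together. We obtain the optimal error up to an absolute constant, with an exponent that does not involve the weights.

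\paragraph{Techniques.} Our algorithm does not use the sum-of-squares hierarchy. It maintains an estimate of the mixture and halves its error in each round. A round first removes the points of the components that are already known. This is the hard step, since a missing component may lie inside a known one that is far heavier. We use logistic regression against a Gaussian to estimate a smoothed version of the data in $L^1$. We then find the thin directions of the missing components from gradients of this estimate.

\subsection{Our Results}

Let $M=\sum_{i\le k}a_i$, where $a_i=w_iG_i$ and the $G_i$ are Gaussian densities on $\R^d$, $d\ge2$. The \emph{Bayes error}
\[
\opt=\opt(M)=\int \big(M-\max_i a_i\big)
\]
is the error of the best classifier that knows the parameters. Let $x_1,\dots,x_n$ be an i.i.d.\ sample from $M$, and let $C_i\subseteq[n]$ index the points drawn from $G_i$. An \emph{$\eps$-corruption} $Y=(y_1,\dots,y_n)$ is produced by an adversary who sees the sample and replaces at most $\eps n$ of its points. We write $\sH(f,g)=\int(\sqrt f-\sqrt g)^2$.

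\begin{theorem}[Main Result]\label{thm:main}
There are an absolute constant $C$ and an algorithm with the following guarantee. It takes $k$, $\eta\in(0,1/2)$, and an $\eps$-corruption of a sample of size
\[
n\ge d^{\,k^2\polylog(k/\eta)}\cdot2^{\poly(k,\log(1/\eta))}
\]
from any mixture $M$ of $k$ Gaussians. In time $\poly(n)$ it outputs a partition $\hat C_1,\dots,\hat C_k$ of $[n]$ and weighted Gaussians $b_1,\dots,b_k$. With probability at least $0.99$, after relabeling,
\[
\frac1n\sum_{i}|C_i\setminus\hat C_i|\le C(\eps+\opt)+\eta
\qquad\text{and}\qquad
\sum_i\sH(a_i,b_i)\le C(\eps+\opt)+\eta .
\]
If the weights are known to be equal, the exponent of $d$ can be taken to be $O(k^2)$.
\end{theorem}

The algorithm needs neither $\eps$ nor $\opt$. For equal weights and pairwise TV distance at least $1-\beta$, we have $\opt\le\sum_{i<j}\int\min(a_i,a_j)\le k\beta/2$. This gives a direct strengthening of the main theorem of \cite{BK20}.

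\begin{corollary}[Separated Mixtures]\label{cor:sep}
If the weights are equal and $d_{TV}(G_i,G_j)\ge1-\eta/k^2$ for $i\ne j$, then $d^{O(k^2)}2^{\poly(k,\log(1/\eta))}$ samples and time suffice to obtain $\min_i|\hat C_i\cap C_i|/|C_i|\ge1-O(k\eps+\eta)$.
\end{corollary}

One might hope for an exponent that depends on $k$ alone for all weights. In the statistical query (SQ) model this is impossible. Here the algorithm learns expectations of $[-1,1]$-valued functions, up to a tolerance, under a distribution within TV distance $\eps$ of $M$. It outputs a classifier $\R^d\to[k]$, whose error is measured on $M$ up to relabeling.

\begin{theorem}[SQ Lower Bound]\label{thm:sq}
For every $C\ge1$ there is $c>0$ such that the following holds. Let $k\ge2$, $0<\eta\le c$ and $m=\lfloor c(k^2+k\sqrt{\log(1/\eta)})\rfloor$, and let $d$ be large enough in terms of these. Suppose an SQ algorithm achieves error $C(\eps+\opt)+\eta$ with probability $1/2$ on every instance. Then it makes at least $2^{d^{1/3}}$ queries or a query of tolerance at most $d^{-m/10}$. When $k\ge\sqrt{\log(1/\eta)}$, the hard instances have equal weights.
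\end{theorem}

\paragraph{Discussion.}
\emph{Dependence on $\eps$.} Theorem~\ref{thm:main} is meaningful for a constant fraction of outliers, independent of $k$. The outliers may thus outnumber every cluster. We have not tried to optimize $C$, and it is large.

\emph{Dependence on $k$ and $\eta$.} For equal weights the exponents in Theorems~\ref{thm:main} and~\ref{thm:sq} agree up to a constant. For general weights a factor $\polylog(k/\eta)$ remains between them. We do not know whether the dimension-free factor $2^{\poly(k,\log(1/\eta))}$ is needed. The $k^2$ lower bound uses a constant $\eps$, and we make no optimality claim for equal weights and $\eps\ll1/k$.

\emph{Model of computation.} We count operations on real numbers, including exponentials, logarithms, eigendecompositions and Gaussian sampling. Covariances are positive definite, and the cost does not depend on their condition numbers. For singular covariances one can add noise $\cN(0,\zeta I)$ to the data. The theorem then holds with the Bayes error of the noisy mixture, which tends to $\opt$ as $\zeta\to0$.

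\subsection{Related Work}

Ivkov and Kothari \cite{IK22} cluster separated mixtures with exponent $\poly(1/w_{\min})$ when $\eps\ll w_{\min}/k$. Mixtures without strong separation are learned robustly in \cite{LM21,BDJ20}. The algorithm of \cite{BDJ20} allows arbitrary weights and has the smaller exponent $O(k)$, but its error is $O(\eps^{c_k})$, with $c_k$ depending on $k$. Liu and Moitra \cite{LM22} estimate the density to error $\tO(\eps)$ for constant $k$ under additional assumptions. Anderson et al.\ \cite{ABB24} obtain much smaller exponents for centered components and for a common covariance, when $\eps\ll w_{\min}$. Dmitriev et al.\ \cite{DBT24} estimate means when outliers outnumber some groups. Zhang and Meila \cite{ZM23} prove a stability theorem for separated spherical mixtures, related to our Lemma~\ref{lem:ident}. The preprint \cite{PSD26} also combines list-decoding with the fitting of positive semidefinite density models. Its list-decoding step has exponent $\poly(1/w_{\min})$.

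We use several known ideas. Section~\ref{sec:list} builds on the quadratic multifilter of \cite{DKL23} and the Paley--Zygmund pruning of \cite{IK22}. The filter in Section~\ref{sec:peel} is a form of noise-contrastive estimation \cite{GH10}. Gradients of smoothed functions are used to find relevant directions in \cite{DKK23}. Our density models are close to those of \cite{RC21}, and our Hellinger tests are of the kind used in \cite{BBS17}. Restricting polynomials to random circles follows \cite{Kan11,EI20}. The lower bound uses the framework of \cite{DKS17}, where deletions in the tails already make robust mean estimation hard. The term $k^2$ comes from truncating parallel pancakes, as in \cite{BRST21}.

\section{Overview}

\paragraph{From references to parameters.} Suppose that for a component $G$ we know a reference Gaussian $\gamma$ such that $\sqrt{G/\gamma}$ is close to a low-degree polynomial. Given such references, $M$ is close to a convex family of densities $\sum_i s_i\gamma_i$, where each $s_i$ is a sum of squares. Maximum likelihood over a convex family is robust in Hellinger distance, so we get a good density estimate $\hat M$. On most of $G_i$ the function $\log\hat M$ is close to the quadratic $\log a_i$, and a robust regression recovers it.

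\paragraph{Finding references.} If $G$ makes up an $\alpha$ fraction of a data set, we find a reference for it in time $d^{O(1/\alpha^2)}$. This suffices for equal weights. In general, if the current error is $\delta$, the missing components that matter have weight $\Omega(\delta/k)$. We would have $\alpha=\Omega(1/k)$ if we could discard the points of the known components.

\paragraph{Peeling.} A missing component may be a thin pancake, in an unknown direction, through the middle of a known one. We cannot discard the known points before finding that direction. We can subtract the known \emph{density}, but deleted points then act as negative mass, and there may be enough of it to cancel $\Omega(k)$ missing components.

We therefore treat all the missing components inside a known one together. We keep a subspace $V$ and smooth the data at scale about $1/k$ outside $V$ and at a tiny scale inside $V$. The smoothed density has degree $\tO(k^2)$ outside $V$, and we estimate it in $L^1$. Since all components see the same smoothing, deleted mass can cancel only its own weight in missing mass. Any pancake that survives leaves a ridge in the estimate. The gradient at a random point then has a fair chance of correlating with its thin direction, and we add that gradient to $V$. At the end, nearly every missing component either has a reference or has been separated from the known points.

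\paragraph{Guessing and selecting.} Many steps succeed only with a small probability, which does not depend on $d$. We repeat the whole procedure and select a candidate that fits the data and has small Bayes error. A stability lemma, with constants free of $k$ and $d$, shows that any such candidate is correct.

\section{Preliminaries}

\paragraph{Conventions.} We fix a small absolute constant $\kappa$, chosen in Section~\ref{sec:main}. From now on $O(\cdot)$ and $\Omega(\cdot)$ hide constants that do not depend on $\kappa$. Put
\[
\nu=(c_\kappa\eta/k)^4,\qquad L=\log(1/\nu),
\]
where $c_\kappa>0$ is small enough in terms of $\kappa$. The notation $\tO(\cdot)$ hides $\poly(L)$ factors. Both $\tO$ and $\poly$ may depend on $\kappa$.

An algorithm \emph{guesses} an object if it runs in time $\poly(n)$ and outputs the object with probability at least $2^{-\poly(k,L)}$. A sequence of $\poly(k,L)$ guesses is again a guess. If an unlucky choice makes a later step undefined or exceeds a stated bound on the number of steps, the run is abandoned.

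We identify densities with measures, and write $a(\psi)=\int\psi\,a$ and $|a|=a(1)$. A finite set of points also stands for its uniform distribution. A \emph{quadratic} is a polynomial of degree at most $2$, and $\|\cdot\|_G$ is the norm of $L^2(G)$. For a tuple $\Gamma=(b_1,\dots,b_k)$ of weighted Gaussians, some possibly zero, we also write $\Gamma=\sum_ib_i$ and put $\sD(M,\Gamma)=\sum_i\sH(a_i,b_i)$. Recall that $\sH(\sum f_i,\sum g_i)\le\sum\sH(f_i,g_i)$, so $\sH(M,\Gamma)\le\sD(M,\Gamma)$. Rescaling the second argument to mass $1$ increases either quantity by a factor of at most $4$.

\begin{fact}[Quadratics of Gaussians]\label{fact:quad}
Let $G=\cN(\mu,\Sigma)$ and let $q$ be a quadratic. Then
\[
\Var_Gq=|\Sigma^{1/2}\nabla q(\mu)|^2+\tfrac12\|\Sigma^{1/2}(\nabla^2q)\Sigma^{1/2}\|_F^2,
\]
and $\|q\|_{L^p(G)}\le(p-1)\|q\|_G$ for $p\ge2$ by hypercontractivity. Hence $G(|q|>t\|q\|_G)\le O(e^{-\Omega(t)})$. Also $\|e^q-1-q\|_G=O(\|q\|_G^2)$ when $\|q\|_G$ is below an absolute constant. If $q\neq0$ is affine, then $G(|q|\le t\|q\|_G)=O(t)$.
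\end{fact}

To compare $G$ with a reference Gaussian $\gamma$, we use coordinates in which $\gamma=\cN(0,I)$. Let $G=\cN(\mu,\Sigma)$ there, let $\lambda_s$ be the eigenvalues of $\Sigma$, and let $\mu_s$ be the corresponding coordinates of $\mu$. With $f=G/\gamma$, the \emph{relative Fisher information} is
\[
\sI(G\|\gamma)=\E_G|\nabla\log f|^2=|\mu|^2+\sum_s(\lambda_s-1)^2/\lambda_s .
\]
Its part in a subspace $V$ with projection $P_V$ is
\[
\sI_V=\E_G|P_V\nabla\log f|^2=|P_V\mu|^2+\tr P_V(\Sigma+\Sigma^{-1}-2I).
\]
Let $\cP(V,m,m')$ be the space of polynomials of degree at most $m$ in the coordinates of $V^\perp$ and at most $m'$ in those of $V$. Its dimension is at most $(d+1)^m(m'+1)^{\dim V}$.

\begin{lemma}[Fisher Information]\label{lem:fisher}
Let $\sI=\sI(G\|\gamma)$ and $\sB=\int\sqrt{G\gamma}$.
\begin{enumerate}
\item[(a)] Every $\lambda_s$ lies in $[1/(\sI+2),\sI+2]$, and $\KL(G\|\gamma)\le\sI/2$. Each of $\|\Sigma-I\|_F^2$, $\sI(\gamma\|G)$ and $\|\log f\|_G^2$ is $O(\sI+\sI^2)$. On quadratics, $\|\cdot\|_G$ and $\|\cdot\|_\gamma$ agree up to a factor $\poly(\sI+2)$.
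\item[(b)] $\sB^{-4}\ge1+\sI/4$.
\item[(c)] The squared $L^2(\gamma)$ distance from $\sqrt f$ to $\cP(V,m,m')$ is at most $\sI_{V^\perp}/(4m)+\sI_V/(4m')$.
\item[(d)] Let $a=wG$, $b=w'\gamma$ and $h=\sH(a,b)/w\le1/4$. Then $\sI\le16h$, $w'=O(w)$, and $\log(a/b)$ has norm $O(\sqrt h)$ under both $G$ and $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the formula for $\sI$, the variance formula in Fact~\ref{fact:quad}, and $2\KL=|\mu|^2+\sum_s(\lambda_s-1-\log\lambda_s)$.

For (b), a Gaussian integral gives
\[
\sB^{-4}=\prod_s\Big(1+\frac{(\lambda_s-1)^2}{4\lambda_s}\Big)\cdot\exp\Big(\sum_s\frac{\mu_s^2}{1+\lambda_s}\Big)\ge(1+A)\Big(1+\sum_s\frac{\mu_s^2}{1+\lambda_s}\Big),
\]
where $A=\sum_s(\lambda_s-1)^2/(4\lambda_s)$. Now use $1+A\ge(1+\lambda_s)/4$ for every $s$.

For (c), $\E_\gamma|P_V\nabla\sqrt f|^2=\sI_V/4$ is the mean degree in $V$ of the Hermite expansion of $\sqrt f$. The same holds for $V^\perp$. Apply Markov's inequality.

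For (d), put $\rho=w'/w$. Then $h=1+\rho-2\sqrt\rho\,\sB$, which is at least $1-\sB^2$ and at least $(1-\sqrt\rho)^2$. Apply (b) and then (a).
\end{proof}

\paragraph{Good samples.} Call $\psi:\R^d\to[0,1]$ \emph{simple} if it is computed by a circuit with at most $D$ gates, each an arithmetic operation, an exponential, a comparison or a real constant. Here $D=d^{\tO(k^2)}2^{\poly(k,L)}$ is large enough for all the explicit functions that we evaluate on the sample. The clean sample is \emph{good} if
\begin{equation}\label{eq:good}
\Big|\frac1n\sum_{t\in C_i}\psi(x_t)-a_i(\psi)\Big|\le\nu\qquad\text{for all $i$ and all simple $\psi$,}
\end{equation}
and if $\frac1{|C_i|}\sum_{t\in C_i}q(x_t)^2\le2\|q\|_{G_i}^2$ for all quadratics $q$ and all $i$ with $w_i\ge\nu$. Note that \eqref{eq:good} extends to averages of simple functions.

\begin{lemma}[Typical Samples]
For $n\ge\poly(D,k,1/\nu)$, the sample is good with probability at least $0.999$. This also holds if the cluster sizes are fixed to be $w_in$.
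\end{lemma}

\begin{proof}
For a fixed circuit shape, the level sets have VC dimension $\poly(D)$ by the Karpinski--Macintyre bound \cite[Theorem 8.14]{AB99}. There are $2^{\poly(D)}$ shapes, so uniform convergence gives \eqref{eq:good}. For the second condition, apply Chebyshev's inequality to each entry of the empirical Gram matrix of an orthonormal basis of quadratics.
\end{proof}

We assume from now on that the sample is good. All remaining probabilities are over the coins of the algorithm.

\section{Clustering Arbitrary Mixtures}\label{sec:main}

In this section we prove Theorem~\ref{thm:main} from the five lemmas below, which are proved in Sections~\ref{sec:peel} to~\ref{sec:tools}.

\begin{definition}[Chart]
A \emph{chart} for $G$ with error $e$ consists of a Gaussian $\gamma$ with $\sI(G\|\gamma)\le\poly(k,L)$ and a space $\cP=\cP(V,m,m')$ with $m=\tO(k^2)$ and $m',\dim V\le\poly(k,L)$, such that $\|\sqrt{G/\gamma}-p\|_\gamma^2\le e$ for some $p\in\cP$.
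\end{definition}

\begin{lemma}[Charts from Peeling]\label{lem:charts}
Suppose that $\eta\le\delta\le1$, $\eps+\opt\le\kappa\delta$ and $\sD(M,\Gamma)\le\delta$. Put $h_i=\sH(a_i,b_i)/w_i$. Given $Y$ and $\Gamma$, one can guess a set $K\subseteq[k]$ and a chart for each $G_i$, $i\in K$, with error $\kappa h_i$. Moreover $\sum_{i\notin K}w_i=O(\kappa\delta)$, and $w_i\ge\kappa\delta/k$ for $i\in K$.
\end{lemma}

\begin{lemma}[Density Fitting]\label{lem:fit}
Let $Z$ be a finite set, let $\gamma_i$ be Gaussians, and let $\cP_i$ be polynomial spaces as above, of total dimension $N$. Let $\mathcal C$ be the convex hull of the densities $p^2\gamma_i$ with $p\in\cP_i$ and $\|p\|_{\gamma_i}=1$. For $0<\xi\le1$, in time $\poly(|Z|,N,d,1/\xi)$ one can find a positive $\hat g\in\mathcal C$ with $\E_Z[g/\hat g]\le1+\xi$ for all $g\in\mathcal C$.
\end{lemma}

\begin{lemma}[Hellinger Test]\label{lem:test}
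For probability densities $g,g'$ let $\phi_{g,g'}=(g-g')/(g+g')$. Then $\E_M\phi_{g,g'}\ge\frac18\sH(M,g')-6\sH(M,g)$.
\end{lemma}

\begin{lemma}[Regression]\label{lem:reg}
Let $a=wG$ with $\nu\le w\le1$, let $\hat M$ be a positive function that we can evaluate, and put $e=\E_G\min\{1,\log^2(\hat M/a)\}$. Given $\gamma$ with $\sI(G\|\gamma)\le\poly(k,L)$, one can guess a weighted Gaussian $b$, possibly zero, with $\sH(a,b)=O(w(e+\nu))$.
\end{lemma}

\begin{lemma}[Hellinger vs Parameter Distance]\label{lem:ident}
For any two mixtures $M,\Gamma$ of $k$ Gaussians, zero weights allowed, $\Gamma$ can be relabeled so that
\[
\sD(M,\Gamma)=O\big(\sH(M,\Gamma)+\opt(M)+\opt(\Gamma)\big).
\]
\end{lemma}

\begin{algorithm}[Clustering]\label{alg:main}\mbox{}
\begin{description}
\item[Given:] The corrupted sample $Y$, and $k$, $\eta$.
\item[Output:] A clustering of $Y$ and a mixture $\hat\Gamma$.
\item[Operation:]\mbox{}
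\begin{enumerate}
\item Start a list $\mathcal L$ with an arbitrary mixture. Run $2^{\poly(k,L)}$ independent trials. Each starts from $\Gamma=0$ and performs the following round $\lceil\log_2(1/\eta)\rceil$ times.
\begin{enumerate}
\item Guess $K$ and charts by Lemma~\ref{lem:charts}.
\item Compute $\hat M$ by Lemma~\ref{lem:fit} from $Y$ and these charts, with $\xi=\nu$.
\item For $i\in K$ guess a new $b_i$ by Lemma~\ref{lem:reg}, and set $b_i=0$ otherwise. If the new $\Gamma$ is nonzero, add $\Gamma/|\Gamma|$ to $\mathcal L$.
\end{enumerate}
\item Estimate $\opt(\Gamma)$ to within $\eta$ for each $\Gamma\in\mathcal L$, by sampling from $\Gamma$. Let $\hat\Gamma$ minimize the sum of this estimate and $\max_{\Gamma'\in\mathcal L}\E_Y\phi_{\Gamma',\Gamma}$.
\item Assign each point to the weighted component of $\hat\Gamma$ that is largest there.
\end{enumerate}
\end{description}
\end{algorithm}

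\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:good}, every test $\phi$ used below satisfies
\begin{equation}\label{eq:emp}
|\E_Y\phi-\E_M\phi|\le2\eps+2k\nu .
\end{equation}

\textbf{One round halves the error.} Assume the hypotheses of Lemma~\ref{lem:charts} and that all guesses succeed. Let $p_i$ be the polynomial from the $i$th chart. Then
\[
\sH\Big(M,\sum_{i\in K}w_ip_i^2\gamma_i\Big)\le\kappa\sum_iw_ih_i+\sum_{i\notin K}w_i=O(\kappa\delta).
\]
Normalizing gives $g\in\mathcal C$ with $\sH(M,g)=O(\kappa\delta)$. Since $\frac{u-1}{u+1}\le\frac{u-1}2$ for $u\ge0$, Lemma~\ref{lem:fit} gives $\E_Y\phi_{g,\hat M}\le\nu$. Lemma~\ref{lem:test} and \eqref{eq:emp} now give $\sH(M,\hat M)=O(\kappa\delta)$.

Let $e_i=\E_{G_i}\min\{1,\log^2(\hat M/a_i)\}$, and let $A_i^*$ be the Bayes regions of $M$, so that $\sum_ia_i(\R^d\setminus A_i^*)=\opt$. On $A_i^*$ we use
\[
a_i\min\{1,\log^2(\hat M/a_i)\}=O\big((\sqrt{\hat M}-\sqrt{a_i})^2\big)=O\big((\sqrt{\hat M}-\sqrt M)^2+M-a_i\big).
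\]
Hence $\sum_iw_ie_i=O(\sH(M,\hat M)+\opt)=O(\kappa\delta)$. By Lemma~\ref{lem:reg}, the new $\Gamma$ has $\sD(M,\Gamma)=O(\kappa\delta)$. We choose $\kappa$ so that this is at most $\delta/2$.

Initially $\sD(M,0)=1$. The halving continues until $\delta\le\max\{\eta,(\eps+\opt)/\kappa\}$, and a whole trial is a guess. From here on $\kappa$ is an absolute constant. Put $\delta_*=\eps+\opt+\eta$. With probability $0.999$, some $\Gamma^*\in\mathcal L$ has $\sD(M,\Gamma^*)=O(\delta_*)$.

\textbf{Selection.} From $b\le2a+2(\sqrt a-\sqrt b)^2$ we get
\[
\opt(\Gamma)\le\sum_ib_i(\R^d\setminus A_i^*)\le2\opt+2\sD(M,\Gamma)
\]
for every $\Gamma$. Since $\phi$ is antisymmetric, Lemma~\ref{lem:test} gives $\E_M\phi_{\Gamma',\Gamma^*}\le6\sH(M,\Gamma^*)$ for every $\Gamma'$. So the objective of $\Gamma^*$ in Step 2 is $O(\delta_*)$. Taking $\Gamma'=\Gamma^*$ shows that the objective of $\hat\Gamma$ is at least $\frac18\sH(M,\hat\Gamma)+\opt(\hat\Gamma)-O(\delta_*)$. By Lemma~\ref{lem:ident}, $\sD(M,\hat\Gamma)=O(\delta_*)$ after relabeling.

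\textbf{Clustering.} If $\hat A_i$ are the Bayes regions of $\hat\Gamma$, then $\sum_ia_i(\R^d\setminus\hat A_i)\le2\opt(\hat\Gamma)+2\sD(M,\hat\Gamma)=O(\delta_*)$. Passing to the corrupted sample adds at most $\eps+k\nu$. Rescaling $\eta$ gives the stated bounds. The claim for equal weights follows from the last paragraph of Section~\ref{sec:peel}.
\end{proof}

\section{Peeling Off Known Components}\label{sec:peel}

In this section we prove Lemma~\ref{lem:charts} and assume its hypotheses. We guess the set $F=\{j:h_j\le\kappa\}$ of \emph{known} components. The others are \emph{missing}, and their total weight is at most $\delta/\kappa$. If $F$ is empty, we go directly to Section~\ref{sec:assemble}.

Partition $\R^d$ into regions $A_j$, $j\in F$, according to which $b_j$ is largest. Let $\eps_jn$ count the corrupted indices $t$ with $x_t\in A_j$ or $y_t\in A_j$. Let $\eps_{ij}n$ count the corrupted $t\in C_i$ with $x_t\in A_j$. Define
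\[
\Delta_j=\eps_j+a_j(A_j^c)+\sum_{i\in F\setminus j}a_i(A_j)+\frac{\kappa\delta}k,\qquad
W_j=\Delta_j+w_jh_j+\sum_{i\notin F}a_i(A_j).
\]
Thus $\Delta_j$ is the mass that we can afford to ignore in $A_j$, and $W_j$ is the scale of the unexplained mass there. Note that $k\nu\le\Delta_j$.

\begin{lemma}\label{lem:budget}
$\sum_j\Delta_j=O(\kappa\delta)$ and $\sum_jW_j=O(\delta/\kappa)$.
\end{lemma}

\begin{proof}
It suffices to bound $\sum_{j\in F}a_j(A_j^c)$. By Lemma~\ref{lem:fisher}(d) and a fourth moment bound, the set where $a_j/b_j\notin[1/3,3]$ has mass $O(w_jh_j^2)$ under both $a_j$ and $b_j$. These masses sum to $O(\kappa\delta)$. The regions $A_j$ are optimal for the $b_j$, so comparing them with the Bayes regions $A_j^*$ of $M$ gives
\[
\sum_ja_j(A_j^c)\le3\sum_jb_j((A_j^*)^c)+O(\kappa\delta)\le9\opt+O(\kappa\delta).\qedhere
\]
\end{proof}

\subsection{Algorithm}

Fix $j\in F$, write $A,\Delta,W$ for $A_j,\Delta_j,W_j$, and use coordinates in which $\gamma=b_j/|b_j|$ is $\cN(0,I)$. Norms $\|\cdot\|_p$ refer to $\gamma$. The symbols $f^{\le2}$ and $f^{>2}$ denote the parts of the Hermite expansion of $f$ of those degrees. By Lemma~\ref{lem:fisher}(d) and Fact~\ref{fact:quad},
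\begin{equation}\label{eq:known}
\|a_j/\gamma\|_2\le2,\qquad\|(a_j/\gamma)^{>2}\|_2=O(w_jh_j).
\end{equation}
For a large constant $C_1$, set
\[
T=\nu^{-2},\quad\tau=\nu^8,\quad\sigma=\frac1{kL^3},\quad m=\lceil L^{C_1}/\sigma^2\rceil,\quad m'=\lceil L^{C_1}/\tau^2\rceil .
\]
Given a subspace $V$, let $\cP=\cP(V,m,m')$. Let $\sN$ be the noise operator
\[
x\mapsto Ux+(I-U^2)^{1/2}z,\qquad z\sim\cN(0,I),\qquad U=\sqrt{1-\tau^2}\,P_V+\sqrt{1-\sigma^2}\,P_{V^\perp}.
\]
It acts on measures and on functions, and it is a self-adjoint contraction of $L^2(\gamma)$. Let $P$ be the measure obtained by applying $\sN$ to the empirical measure of $Y$ restricted to $A$. We can sample from $P$, and $|P|\le1$.

\begin{lemma}[Logistic Filter]\label{lem:filter}
With probability $0.9$, in time $\poly(n)$, we can find simple $\omega:\R^d\to[0,1]$ and an explicit $g:\R^d\to[0,T]$ such that $\gamma(1-\omega)\le3/T$ and
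\begin{equation}\label{eq:match}
|P(\omega p^2)-\gamma(gp^2)|\le\nu\|p\|_2^2\qquad\text{for all }p\in\cP .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi(x)$ be the vector of values of an orthonormal basis of $\cP$. Let $\Omega=\{|\Phi|^2\le T\dim\cP\}$, so that $\gamma(\Omega^c)\le1/T$. For a symmetric matrix $X$ put $s=\Phi^\top X\Phi$ and
\[
\mathcal E(X)=P\big(\1_\Omega\log(1+e^{-s})\big)+T\gamma\big(\1_\Omega\log(1+e^s)\big),\quad
\omega=\frac{\1_\Omega}{1+e^s},\quad g=\frac{T\1_\Omega e^s}{1+e^s}.
\]
Then $\nabla\mathcal E=\gamma(g\Phi\Phi^\top)-P(\omega\Phi\Phi^\top)$. The function $\mathcal E$ is nonnegative, $\mathcal E(0)\le2T$, and $\nabla\mathcal E$ is $\poly(T\dim\cP)$-Lipschitz. The integrands in $\nabla\mathcal E$ are polynomially bounded, so we can estimate it by sampling. Gradient descent therefore reaches $\|\nabla\mathcal E\|_F\le\nu$ in polynomial time, which gives \eqref{eq:match}. Taking $p=1$ gives $\gamma(g)\le2$, and $1-\omega=\1_{\Omega^c}+g/T$.
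\end{proof}

We think of $\omega$ as the probability of accepting a noisy point. The lemma says that the accepted data has the moments of a bounded density $g$, and that almost all of $\gamma$ is accepted.

\begin{algorithm}[Peeling]\label{alg:peel}\mbox{}
\begin{description}
\item[Given:] $Y$, $b_j$ and $A$.
\item[Output:] A subspace $V$ and a filter $\omega$.
\item[Operation:] Start from $V=0$ and perform $\poly(k,L)$ rounds. Return the pair $(V,\omega)$ from Step 1 of a uniformly random round.
\begin{enumerate}
\item Compute $\omega$ and $g$ for the current $V$.
\item Compute $r\in\cP$ with $\|r-(\sN g)^{>2}\|_2\le\nu$.
\item Draw $y\sim\gamma$ and add $P_{V^\perp}\nabla r(y)$ to $V$.
\end{enumerate}
\end{description}
\end{algorithm}

In Step 2 we estimate the Hermite coefficients of $g$ by sampling. The part of $\sN g$ outside $\cP$ has norm at most $T\exp(-L^{C_1}/2)$, which is negligible.

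\subsection{The Geometry of Accepted Components}

Fix a round. Let $\tilde a_i=\omega\cdot\sN(a_i\1_A)$ be the accepted piece of the $i$th component. For the simple functions $\psi$ used below, \eqref{eq:good} gives
\begin{equation}\label{eq:pieces}
\tilde a_i(\psi)\le P(\omega\psi)+\eps_{ij}+\nu,\qquad\Big|P(\omega\psi)-\sum_i\tilde a_i(\psi)\Big|\le\eps_j+k\nu .
\end{equation}
Apply \eqref{eq:match} to $p=q^l$, where $q$ is a quadratic and $l=O(L)$. Hypercontractivity, Markov's inequality and \eqref{eq:pieces} give $\Lambda=O(L)$, with $\Lambda\ge L$, such that
\begin{equation}\label{eq:tail}
\tilde a_i\big(|q|>\Lambda\|q\|_2\big)\le\eps_{ij}+2\nu\qquad\text{for every quadratic }q .
\end{equation}
Call a missing component \emph{substantial} if $|\tilde a_i|\ge\eps_{ij}+2\nu+\kappa^2w_i/k$. The pieces of the other missing components have total mass $O(\Delta)$.

\begin{lemma}\label{lem:geom}
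Let $G_i=\cN(\mu,\Sigma)$ be substantial. Then
\begin{equation}\label{eq:geom}
|\mu|^2+\|\Sigma\|=\tO(k^2),\qquad\sum_s\min\{1,(\lambda_s-1)^2\}=\tO(1).
\end{equation}
Moreover $\tilde a_i\le e^{\tO(1)}\gamma$ outside a set of $\tilde a_i$-mass $\eps_{ij}+2\nu$. These bounds do not depend on $C_1$.
\end{lemma}

\begin{proof}
The Gaussian $G=\sN G_i$ has mean $U\mu$ and covariance $I+U(\Sigma-I)U$. Since $U^2\succeq I/2$, it suffices to prove \eqref{eq:geom} for $G$. In the rest of the proof, $\mu_s,\lambda_s$ refer to $G$.

By \eqref{eq:tail}, $G(|q|\le\Lambda\|q\|_2)\ge\kappa^2/k$ for every quadratic $q$. For linear $q$, anti-concentration gives $\|q\|_G\le\tO(k)\|q\|_2$, which is the first bound. For general $q$, concentration gives
\[
|\E_Gq|\le O(L)\big(\|q\|_2+\sqrt{\Var_Gq}\big).
\]
Take
\[
q=\sum_s\frac{\lambda_s-1}{(1+\lambda_s)^2}(x_s^2-1)+\sum_s\frac{2\mu_sx_s}{1+\lambda_s},\qquad
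S=\sum_s\Big(\frac{\lambda_s-1}{\lambda_s+1}\Big)^2+\sum_s\frac{\mu_s^2}{1+\lambda_s}.
\]
Then $\E_Gq\ge S$, while $\|q\|_2^2$ and $\Var_Gq$ are $O(S)$. So $S=O(L^2)$, which gives the second bound.

Now $\log(G/\gamma)$ is a sum over the coordinates $s$. At most $9S$ of them have $\lambda_s\notin[1/2,2]$. Each of these contributes at most $x_s^2/2+\log(1/\tau)$, because $\lambda_s\ge\tau^2$. The other coordinates have Fisher information $O(S)$, so by Lemma~\ref{lem:fisher}(a) their sum has norm $\tO(1)$. Thus $\log(G/\gamma)\le q'$ for a quadratic $q'$ with $\|q'\|_2=\tO(1)$. Apply \eqref{eq:tail} to $q'$, and use $\tilde a_i\le G$.
\end{proof}

\subsection{Estimating the Smoothed Density in $L^1$}

A polynomial that is bounded on most of $\gamma$ can be very large on the outliers. We therefore use \eqref{eq:match} only through lower bounds on squares, where outliers cannot hurt us. The next lemma provides the squares.

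\begin{lemma}\label{lem:sqrt}
If $|\psi|\le1$, then $\sqrt{2+\sN\psi}$ is within $\exp(-\Omega(L^{C_1/2}))$ of $\cP$ in $L^2(\gamma)$.
\end{lemma}

\begin{proof}
Write $(\sN\psi)^l$ as an expectation over $l$ independent noise vectors. Their mean is independent of their differences. So $(\sN\psi)^l(x)=\E\,\Psi(Ux+((I-U^2)/l)^{1/2}z)$ for some $\Psi$ with $|\Psi|\le1$. After rescaling the argument of $\Psi$, this is a noise operator of the same form, whose matrix $U_l$ satisfies $I-U_l^2\succeq(I-U^2)/l$. Hence the part of $(\sN\psi)^l$ outside $\cP$ has norm at most $\exp(-L^{C_1}/2l)$. The $l$th Taylor coefficient of $\sqrt{2+u}$ has absolute value at most $2^{1-l}$. Summing over $l$ gives the claim.
\end{proof}

Let $\tilde a=\sN a_j+\sum_{i\text{ substantial}}\tilde a_i$.

\begin{lemma}[$L^1$ Estimate]\label{lem:L1}
$\|\sN g-(\sN\tilde a)/\gamma\|_1=O(\Delta)$.
\end{lemma}

\begin{proof}
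By \eqref{eq:known} and Cauchy--Schwarz, $(\sN a_j)(1-\omega)=O(\nu)$. So $\tilde a$ and $\sum_i\tilde a_i$ differ by mass $O(\Delta)$. By \eqref{eq:pieces},
\begin{equation}\label{eq:close}
|P(\omega\psi)-\tilde a(\psi)|=O(\Delta)\qquad\text{for simple }\psi .
\end{equation}
Now let $\psi$ be any measurable function with $|\psi|\le1$. Put $f=2+\sN\psi$, and let $p$ be the projection of $\sqrt f$ on $\cP$. Let $B=e^{\tO(1)}$ be the density bound in Lemma~\ref{lem:geom}. For large $C_1$, Lemma~\ref{lem:sqrt} gives $\|p-\sqrt f\|_2\le\nu/(BT)$. By \eqref{eq:match} and \eqref{eq:close},
\[
\gamma(gf)\ge\gamma(gp^2)-O(\nu)\ge P(\omega p^2)-O(\nu)\ge\tilde a(\min\{p^2,3\})-O(\Delta).
\]
Pointwise, $|f-\min\{p^2,3\}|\le\min\{3,4|p-\sqrt f|\}$. By \eqref{eq:known}, its integral against $\sN a_j$ is $O(\nu)$. By Lemma~\ref{lem:geom}, its integral against a substantial $\tilde a_i$ is $O(\eps_{ij}+\nu)$. Thus $\gamma(gf)\ge\tilde a(f)-O(\Delta)$.

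Taking $p=1$ in \eqref{eq:match} and using \eqref{eq:close} gives $\gamma(g)\le|\tilde a|+O(\Delta)$. Subtracting twice this inequality leaves $\gamma(g\,\sN\psi)\ge\tilde a(\sN\psi)-O(\Delta)$. This holds for all $|\psi|\le1$, which is the claim.
\end{proof}

Let $\rho=\sN g-(\sN^2a_j)/\gamma$. By Lemma~\ref{lem:L1}, $\|\rho\|_1=O(W)$, and clearly $\|\rho\|_2\le T+2$. For a quadratic $q$ with $\|q\|_2=1$, splitting the integral at $|q|=O(L)$ gives $\gamma(\rho q)=O(LW)$. So $\|\rho^{\le2}\|_2=O(LW)$. Together with \eqref{eq:known}, this gives
\begin{equation}\label{eq:r}
\|r-\rho\|_2=O(LW),\qquad\|r\|_1=O(LW).
\end{equation}
In other words, dropping the Hermite degrees up to $2$ removes the known component, however heavy it is.

\subsection{Finding Thin Directions}

For a substantial $G_i=\cN(\mu,\Sigma)$, let $\Theta$ be the span of the eigenvectors of $\Sigma$ with eigenvalue below $1/2$. Let $\hat\Sigma$ agree with $\Sigma$ on $\Theta$ and with $I$ on $\Theta^\perp$. By \eqref{eq:geom},
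\[
\dim\Theta=\tO(1),\qquad\hat\Sigma\preceq I,\qquad\tfrac12\hat\Sigma\preceq\Sigma\preceq\tO(k^2)\hat\Sigma .
\]
Let $\hat\Sigma|_V$ be the restriction of this quadratic form to $V$. Let $\hat\Sigma^V$ be its Schur complement on $V^\perp$, so that $v^\top\hat\Sigma^Vv=\min_{u\in v+V}u^\top\hat\Sigma u$. Call a substantial component \emph{resolved} if $\hat\Sigma|_V\succeq\tau I$ and $\hat\Sigma^V\succeq\sigma^2I$.

\begin{lemma}[Peeling]\label{lem:peel}
For an absolute constant $C_2$, Algorithm~\ref{alg:peel} guesses $(V,\omega)$ such that
\begin{equation}\label{eq:goal}
\sum_{i\ \mathrm{substantial,\ not\ resolved}}|\tilde a_i|\le C_2\Delta+\kappa^2W .
\end{equation}
\end{lemma}

\begin{proof}
Consider a round in which \eqref{eq:goal} fails. For each component in the sum we define a slab $S_i$ that contains all but $\nu$ of the mass of $\sN^2G_i$. It then contains all but $\nu$ of $\sN\tilde a_i$.

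\textbf{Components that are thin inside $V$.} Suppose $\hat\Sigma|_V$ has an eigenvalue below $\tau$. Then $\sN^2G_i$ has variance $\tO(k^2\tau)$ in that direction, so we can take $\gamma(S_i)=\tO(k\sqrt\tau)\le\nu/T$. Since $\sN g\le T$, Lemma~\ref{lem:L1} shows that the union of these slabs has $\sN\tilde a$-mass $O(\Delta)$. So these components contribute $O(\Delta)$ to the sum.

\textbf{The other components.} Here $\hat\Sigma|_V\succeq\tau I$, and $\hat\Sigma^V$ has a unit eigenvector $v_i\in V^\perp$ with eigenvalue below $\sigma^2$. Choose $u\in v_i+V$ with $u^\top\hat\Sigma u\le\sigma^2$. The triangle inequality in the norm given by $\hat\Sigma$ shows that $\sqrt\tau|P_Vu|\le1+\sigma$. Let $u'=P_\Theta u$. Then $|u-u'|\le\sigma$ and $u'^\top\Sigma u'\le\sigma^2$, and so
\[
|P_{V^\perp}u'|\le2,\qquad|P_Vu'|\le3/\sqrt\tau,\qquad\langle u',v_i\rangle\ge1/2 .
\]
Under $\sN^2G_i$, the function $\langle U^{-2}u',x\rangle$ has variance $O(\sigma^2+\tau)=O(\sigma^2)$. We can therefore take a slab $S_i$ that meets every line parallel to $v_i$ in an interval of length at most $\sigma'=O(\sigma\sqrt L)$.

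Let $S$ be the union of these slabs, so that $\gamma(S)\le k\sigma'=O(L^{-5/2})$. For large $C_2$, Lemma~\ref{lem:L1} and the failure of \eqref{eq:goal} give $\gamma(\rho\1_S)\ge\kappa^2W$. By \eqref{eq:r} and Cauchy--Schwarz,
\[
\gamma(|r|\1_S)\ge\kappa^2W-O(L^{-1/4}W)\ge\kappa^2W/2 .
\]
Hence $\gamma(|r|\1_{S_i})\ge\kappa^2W/2k$ for some $i$. Let $v=v_i$, and let $\bar r$ be the Gaussian average of $r$ along $v$. Then $\gamma(|\bar r|\1_{S_i})\le\sigma'\|r\|_1\le\kappa^2W/4k$. The one-dimensional Gaussian Poincar\'e inequality in $L^1$ gives
\[
\|\partial_vr\|_1=\Omega(\|r-\bar r\|_1)=\Omega(\kappa^2W/k).
\]

\textbf{A random gradient correlates with $v$.} Fix the coordinates in $V$, and let $x,z$ be independent standard Gaussians in $V^\perp$. Then $\theta\mapsto r(x\cos\theta+z\sin\theta)$ is a trigonometric polynomial $t$ of degree at most $m$. The Bernstein--Zygmund inequality states that $\int|t'|\le m\int|t|$. Taking expectations gives $\E_\gamma|P_{V^\perp}\nabla r|=O(m\|r\|_1)=\tO(mW)$.

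So, for some $\zeta=1/\tO(km)$, half of $\|\partial_vr\|_1$ comes from the set where $|\partial_vr|>\zeta|P_{V^\perp}\nabla r|$. Also $\|\partial_vr\|_2\le\sqrt m\,(T+1)$ and $W\ge\nu$. By Cauchy--Schwarz, this set has measure $2^{-O(L)}$. With that probability, Step 3 adds to $V$ a unit vector $v'\in V^\perp$ with $|\langle v',v\rangle|\ge\zeta$.

\textbf{Progress.} Adding $v'$ multiplies $\det(\hat\Sigma|_V)$ by $v'^\top\hat\Sigma^Vv'$. This factor is at most $1$ for every component. For the component $i$ it is at most $1-\zeta^2/2$, because $v$ is an eigenvector of $\hat\Sigma^V$. On the other hand, $\hat\Sigma|_V$ has at most $\dim\Theta$ eigenvalues different from $1$. So $\det(\hat\Sigma|_V)\ge\tau^{\dim\Theta}=e^{-\tO(1)}$ as long as $\hat\Sigma|_V\succeq\tau I$. The matrix $\hat\Sigma$ does not depend on the round, so each component plays the role of $i$ at most $\tO(\zeta^{-2})$ times. If all draws succeed, \eqref{eq:goal} holds in one of the first $\tO(k\zeta^{-2})$ rounds.
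\end{proof}

\begin{lemma}\label{lem:resolved}
If $G_i$ is resolved, then from $\gamma$ and $V$ one can guess a chart for $G_i$ with error $\kappa^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:geom}, the mean and the eigenvalues that are at least $1/2$ contribute $\tO(k^2)$ to $\sI(G_i\|\gamma)$. The rest of $\Sigma+\Sigma^{-1}-2I$ has rank $\dim\Theta$ and is dominated by $\hat\Sigma^{-1}$. The restriction of $\hat\Sigma^{-1}$ to $V^\perp$ is $(\hat\Sigma^V)^{-1}\preceq\sigma^{-2}I$. Hence $\sI_{V^\perp}=\tO(k^2)$.

The marginal of $G_i$ on $V$ has a mean of norm $\tO(k)$ and eigenvalues in $[\tau/2,\tO(k^2)]$. From a grid of size $2^{\poly(k,L)}$ we guess an affine change of coordinates on $V$. After it, this marginal has a mean of norm at most $1$ and eigenvalues in $[1/2,2]$. Let $\gamma'$ be the standard Gaussian in the new coordinates. This leaves $\sI_{V^\perp}$ unchanged. In the new coordinates, the standard deviation of $G_i$ along a unit vector $u$ is at least
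\[
\max\big\{\tfrac\sigma2|P_{V^\perp}u|,\ \tfrac12|P_Vu|-\tO(k)|P_{V^\perp}u|\big\}\ge1/\poly(k,L).
\]
So $\sI_V\le\poly(k,L)$, and Lemma~\ref{lem:fisher}(c) gives the chart.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:charts}}\label{sec:assemble}

Run Algorithm~\ref{alg:peel} for each $j\in F$, obtaining $\sN_j$ and $\omega_j$. Drop each point $y\in Y\cap A_j$ independently with probability $(\sN_j\omega_j)(y)$, and let $Z$ be the set that remains. With high probability, the number of points dropped from each cluster is within $\nu n$ of its mean. A known component leaves at most $(a_j(A_j^c)+O(\nu))n$ uncorrupted points in $Z$. By Lemma~\ref{lem:budget}, $|Z|=O(\delta n/\kappa)$. If $F$ is empty, take $Z=Y$, and the same bound holds because then $\delta\ge\kappa$.

Exclude from $K$ the components with $w_i<\kappa\delta/k$. For each of the others, guess which of the following cases applies.

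\emph{Known components.} Use $\gamma_i=b_i/|b_i|$, $V=0$ and degree $\lceil4/\kappa\rceil$. By Lemma~\ref{lem:fisher}(c,d), the error is at most $\kappa h_i$.

\emph{Missing components resolved by some $j$.} Guess $j$ and use Lemma~\ref{lem:resolved}. The error is at most $\kappa^2\le\kappa h_i$.

\emph{Other missing components.} By Lemmas~\ref{lem:budget} and~\ref{lem:peel}, the total number of their points that are dropped or corrupted is at most
\[
\Big(\sum_j\big(O(\Delta_j)+\kappa^2W_j\big)+\eps+O(k^2\nu)\Big)n=O(\kappa\delta n).
\]
Exclude from $K$ those that lose more than $1\%$ of their points. Their total weight is $O(\kappa\delta)$. For each of the rest, $Z$ contains $99\%$ of the cluster, and $|C_i|\ge\alpha|Z|$ with $\alpha=\kappa^3/k$. Lemma~\ref{lem:list} below guesses $\gamma_i$ with $\sI(G_i\|\gamma_i)=O(\alpha^{-2})$. With $V=0$ and degree $O(\alpha^{-2}\kappa^{-2})$, this is a chart with error $\kappa^2$. \qed

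\paragraph{Equal weights.} In this case we skip Algorithm~\ref{alg:peel} and take $Z=Y$. Every missing component falls under the last case, so all degrees are $O_\kappa(k^2)$ and $V=0$ throughout.

\section{Finding a Gaussian among Outliers}\label{sec:list}

Fix $\alpha\in(0,1/2]$, and put $J=10^{11}/\alpha^2$ and $m=\lceil10J\rceil$. A \emph{test set} is a set $\{p>0\}$ or $\{p\ge0\}$ with $\deg p\le2m$. A finite set $S$ \emph{represents} $G$ if $|S(E)-G(E)|\le0.01$ for all test sets $E$, and $\E_Sq^2\le2\E_Gq^2$ for all quadratics $q$. In a good sample, the clean points of each cluster of weight at least $\kappa\eta/k$ represent their component.

\begin{lemma}[Finding a Reference]\label{lem:list}
Suppose that $S$ represents $G$, that $Z$ contains $99\%$ of $S$, and that $|S|\ge\alpha|Z|$. In time $\poly(|Z|,d^m)$ one can output, with probability $2^{-\poly(1/\alpha)}$, a Gaussian $\gamma$ with $\sI(G\|\gamma)\le J$.
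\end{lemma}

We first prove this given a starting point at bounded divergence. A distribution $P$ \emph{carries} $G$ if $P(E)\ge\alpha(G(E)-0.02)$ for all test sets $E$. Thus $Z$ carries $G$. Let $\mathsf U_t$ be the noise operator $x\mapsto\sqrt t\,x+\sqrt{1-t}\,z$. Test sets are closed under affine maps, so if $P$ carries $G$ then $\mathsf U_tP$ carries $\mathsf U_tG$.

\begin{lemma}[Descent]\label{lem:descent}
Suppose we can sample from a distribution $P$ that carries $G$, and we are given $\gamma$ with $\KL(G\|\gamma)\le\poly(1/\alpha)$. Then the conclusion of Lemma~\ref{lem:list} holds.
\end{lemma}

\begin{proof}
We give a step that, if $\sI(G\|\gamma)>J$, decreases $\KL(G\|\gamma)$ by $\poly(\alpha)$ with probability $2^{-\poly(1/\alpha)}$. It then suffices to take $\poly(1/\alpha)$ steps and output a random iterate. Let $\gamma=\cN(0,I)$. The bound on $\KL$ gives $|\mu|,\|\Sigma-I\|_F\le\poly(1/\alpha)$.

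\textbf{Choosing the noise.} The function
\[
t\mapsto\sI(\mathsf U_tG\|\gamma)=t|\mu|^2+\sum_s\frac{t^2(\lambda_s-1)^2}{1+t(\lambda_s-1)}
\]
increases from $0$ to more than $J$. While it is at most $J$, every denominator is at least $1/(J+2)$, so its derivative is at most $\poly(1/\alpha)$. Draw $t\in[0,1]$ uniformly. With probability $\poly(\alpha)$, the Gaussian $G'=\mathsf U_tG$ has $\sI(G'\|\gamma)\in[J/2,J]$.

\textbf{A distinguishing test.} Draw a set $Z'$ of $d^{O(m)}$ points from $\mathsf U_tP$. By uniform convergence, with constant probability $Z'(E)\ge\alpha(G'(E)-0.03)$ for all test sets. Apply Lemma~\ref{lem:fit} to $Z'$ and $\gamma$. It gives a sum of squares $s$, of degree at most $2m$, such that $\E_\gamma s=1$ and $\E_{Z'}[p^2/s]\le2$ whenever $\deg p\le m$ and $\|p\|_\gamma\le1$.

Let $f=G'/\gamma$, and let $p$ be the Hermite truncation of $\sqrt f$ at degree $m$. Lemma~\ref{lem:fisher}(b,c) and Markov's inequality on $Z'$ give
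\[
G'(f\le10^3/\alpha)\le\sqrt{10^3/\alpha}\;\sB\le0.1,\qquad
G'(p^2<f/4)\le4\|p-\sqrt f\|_\gamma^2\le0.1,
\]
and $G'(p^2>20s/\alpha)\le0.13$. Outside these three events, $s\ge10$. Since $\gamma(s\ge10)\le0.1$, the test $\psi=\1\{s\ge10\}$ has $\E_{G'}\psi-\E_\gamma\psi\ge1/2$.

\textbf{A distinguishing quadratic.} For $u\in[0,1]$, let $G_u$ be the Gaussian with the mean and covariance of $(1-u)\gamma+uG'$. Then $\sI(G_u\|\gamma)\le\poly(J)$. By the mean value theorem, $\frac d{du}\E_{G_u}\psi\ge1/2$ at some $u$. Let $q^*$ be the projection of $\psi$ on the quadratics in $L^2(G_u)$. The score $\partial_u\log G_u$ is a quadratic, so the derivative is unchanged if we replace $\psi$ by $q^*$. The expectation of a fixed quadratic is affine in $u$. Hence $\E_{G'}q^*-\E_\gamma q^*\ge1/2$.

By Lemma~\ref{lem:proj} below and Lemma~\ref{lem:fisher}(a), with probability $2^{-\poly(J)}$ we obtain a quadratic $q$ with $\E_{G'}q-\E_\gamma q\ge1/4$ and $\|q\|_\gamma\le B=\poly(J)$. Put $\bar q=\mathsf U_tq-\E_\gamma q$. Then $\E_\gamma\bar q=0$, $\|\bar q\|_\gamma\le B$ and $\E_G\bar q\ge1/4$. Replace $\gamma$ by the Gaussian proportional to $e^{\beta\bar q}\gamma$, where $\beta$ is a small multiple of $B^{-2}$. By Fact~\ref{fact:quad}, the divergence changes by
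\[
-\beta\,\E_G\bar q+\log\E_\gamma e^{\beta\bar q}\le-\beta/4+O(\beta^2B^2)\le-\beta/8.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
We maintain weights in $[0,1]$ on $Z$, initially all $1$. Dividing them by $|Z|$ gives a measure $\omega$. Let $w=|S|/|Z|\ge\alpha$. The \emph{loss} is the mass removed from points of $S$, and we keep it below $w/10$. Then
\begin{equation}\label{eq:inv}
\omega(E)\ge w(G(E)-1/8)\qquad\text{for all test sets }E .
\end{equation}
Let $\bar\omega=\omega/|\omega|$, and let $\gamma$ be the Gaussian with the mean and covariance of $\bar\omega$. By \eqref{eq:inv} and anti-concentration, $\E_G\ell^2\le O(1/\alpha)\E_\gamma\ell^2$ for affine $\ell$. So $\gamma$ is nondegenerate, and we may take $\gamma=\cN(0,I)$. Then $\Sigma+\mu\mu^\top\preceq O(1/\alpha)I$. Call a quadratic \emph{normalized} if $\Var_\gamma q=1$. Every normalized $q$ has $\Var_Gq=O(\alpha^{-2})$.

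For a large constant $C$, put $r^2=C\alpha^{-3}$, $R=Cr^2/\alpha$ and $\tau=\alpha/(CJ^2R)$. In each iteration we find the normalized $q$ that maximizes $\Var_{\bar\omega}q$, which is an eigenvector computation. Let $a$ be least with $\omega(q\le a)\ge\alpha/8$, and let $b$ be greatest with $\omega(q\ge b)\ge\alpha/8$.

\emph{Case 1: $\Var_{\bar\omega}q>R$ and $b-a>r$.} Remove $\{q\le a\}$ or $\{q\ge b\}$, chosen by a fair coin. On one of them $|q-\E_Gq|\ge r/2$, and removing that one loses $O(w/(\alpha r)^2)$. This case occurs at most $8/\alpha$ times.

\emph{Case 2: $\Var_{\bar\omega}q>R$ and $b-a\le r$.} By \eqref{eq:inv}, $G(a\le q\le b)\ge1/2$, so $\E_G(q-a)^2=O(r^2)$. Multiply the weights by $1-(q-a)^2/\max(q-a)^2$, with the maximum taken over the support of $\omega$. The loss is an $O(r^2/R)$ fraction of the mass removed. This step is deterministic and sets a weight to zero, so it occurs at most $|Z|$ times.

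\emph{Case 3: $\Var_{\bar\omega}q\le R$.} Chebyshev's inequality and \eqref{eq:inv} give $|\E_Gq'-\E_\gamma q'|=O(\sqrt{R/\alpha})$ for every normalized $q'$. Hence $|\mu|,\|\Sigma-I\|_F\le\poly(1/\alpha)$. We flip a coin to guess whether $\Sigma\succeq\tau I$. If so, $\KL(G\|\gamma)\le\poly(1/\alpha)$, and we finish by applying Lemma~\ref{lem:descent} to $Z$.

If not, $G'=\mathsf U_{1-\tau}G$ has least eigenvalue in $[\tau,2\tau]$, and $\KL(G'\|\gamma)\le\poly(1/\alpha)$. Lemma~\ref{lem:descent}, applied to $\mathsf U_{1-\tau}Z$, gives $\gamma'=\cN(\mu',\Sigma')$ with $\sI(G'\|\gamma')\le J$. Let $v$ be a unit bottom eigenvector of $\Sigma'$, and put $\ell(x)=\langle v,x-\mu'/\sqrt{1-\tau}\rangle$. By Lemma~\ref{lem:fisher}(a), $v^\top\Sigma'v=O(J\tau)$ and $\E_G\ell^2=O(J^2\tau)$. We remove $\{|\ell|>1/2\}$, which loses $O(wJ^2\tau)$.

Under $\bar\omega$ we have $\E\ell^2\ge1$ and $\E\ell^4\le O(R)(\E\ell^2)^2$. By the Paley--Zygmund inequality, the mass removed is $\Omega(\alpha/R)$. So such a cut occurs $O(R/\alpha)$ times.

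In each case the total loss is $O(w/C)$, so \eqref{eq:inv} is maintained. There are $\poly(1/\alpha)$ random steps, and each succeeds with probability $2^{-\poly(1/\alpha)}$.
\end{proof}

\section{Hellinger vs Parameter Distance for Mixtures}

In this section we prove Lemma~\ref{lem:ident}. We need a simple Remez inequality.

\begin{fact}\label{fact:remez}
Let $t$ be a trigonometric polynomial of degree at most $2$. If $|t|\le1$ on half of an arc $I$, then $|t|<5\cdot10^6$ on the closure of $I$.
\end{fact}

\begin{proof}
Choose greedily five points $\theta_a$ of that half, at pairwise circular distance at least $|I|/20$. Then
\[
t(\theta)=\sum_at(\theta_a)\prod_{b\ne a}\frac{\sin((\theta-\theta_b)/2)}{\sin((\theta_a-\theta_b)/2)} .
\]
For $\theta\in I$ each ratio has absolute value at most $10\pi$, and $5(10\pi)^4<5\cdot10^6$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ident}]
Put $\delta=\sH(M,\Gamma)+\opt(M)+\opt(\Gamma)$ and $c=10^{-7}$. Call $x$ \emph{clean} if, at $x$,
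\[
|\log(\Gamma/M)|\le c,\qquad\max_ia_i\ge e^{-c}M,\qquad\max_jb_j\ge e^{-c}\Gamma .
\]
At every other point, $M+\Gamma=O\big((\sqrt M-\sqrt\Gamma)^2+(M-\max a_i)+(\Gamma-\max b_j)\big)$. So the points that are not clean have $(M+\Gamma)$-mass $O(\delta)$. Let $R_{ij}$ be the set of clean points where $a_i$ and $b_j$ attain the maxima. Let $\beta_i=1-G_i(\bigcup_jR_{ij})$, so that $\sum_iw_i\beta_i=O(\delta)$.

Fix $i$ with $w_i>0$. Call the points of $R_{ij}$ \emph{good, with label $j$}, and call all points outside $\bigcup_jR_{ij}$ \emph{bad}. The quadratic $\ell_j=\log(b_j/a_i)$ satisfies $|\ell_j|\le2c$ at good points with label $j$, and $\ell_j<-1$ at all other good points.

Center $G_i$ at the origin, draw $x,z\sim G_i$ independently, and consider the circle $\theta\mapsto x\cos\theta+z\sin\theta$. Each of its points has law $G_i$. We claim that \emph{if two labels occur on the circle, then at least a third of the circle is bad.}

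To see this, take a good point with label $j$, and let $I$ be the connected component of $\{\ell_j>-1\}$ on the circle that contains it. Another label occurs, so $I$ is a proper arc, and $\ell_j=-1$ at its ends. All good points of $I$ have $|\ell_j|\le2c$. By Fact~\ref{fact:remez} they fill at most half of $I$. Finitely many such arcs cover the good points, and a minimal subcover contains each point at most twice. So the good measure is at most twice the bad measure, which proves the claim.

By Markov's inequality, two labels occur with probability at most $3\beta_i$. Therefore
\[
\max_jG_i(R_{ij})\ge\sum_jG_i(R_{ij})^2=\Pr[x,z\text{ are good with the same label}]\ge1-5\beta_i .
\]
Let $\pi(i)$ be the maximizing label. On $R_{ij}$ we have $M+\Gamma\le3a_i$, so the sets $R_{ij}$ with $j\ne\pi(i)$ have total $(M+\Gamma)$-mass $O(\delta)$. Exchanging $M$ and $\Gamma$ gives a map $\pi'$ with the same property. The pairs with $j=\pi(i)$ and $i=\pi'(j)$ form a partial matching. Extend it to a permutation, and relabel so that this is the identity. Then the complement of $\bigcup_iR_{ii}$ has $(M+\Gamma)$-mass $O(\delta)$.

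On this complement, $\sum_l(\sqrt{a_l}-\sqrt{b_l})^2\le M+\Gamma$. On $R_{ii}$ the same sum is at most
\[
4(M-a_i)+4(\Gamma-b_i)+3(\sqrt M-\sqrt\Gamma)^2 .
\]
Integrating gives $\sD(M,\Gamma)=O(\delta)$.
\end{proof}

\section{Toolkit}\label{sec:tools}

We prove the remaining lemmas here. Let $\Pi_G$ be the orthogonal projection on the quadratics in $L^2(G)$.

\begin{lemma}[Guessing a Projection]\label{lem:proj}
Let $B\ge2$ and $0<\xi<1$. Given $\gamma$ and evaluation access to $\psi:\R^d\to[-1,1]$, one can output a quadratic $q$ using $\poly(d,B/\xi)$ operations and evaluations. For every $G$ with $\sI(G\|\gamma)\le B$, with probability $2^{-\poly(B/\xi)}$ it satisfies $\|q-\Pi_G\psi\|_G\le\xi$.
\end{lemma}

\begin{proof}
Let $\gamma=\cN(0,I)$, $s^2=1/(2B+4)$ and $\Psi=\psi*\cN(0,s^2I)$. Put $G^-=\cN(\mu,\Sigma-s^2I)$ and $\gamma^-=\cN(0,(1-s^2)I)$. Then $\sI(G^-\|\gamma^-)\le4B$.

The first two derivatives of $\E_G\psi$ in $\mu$ are inner products of $\psi$ with quadratics. So the gradient of $\Pi_G\psi$ at $\mu$ is $\E_{G^-}\nabla\Psi$, and its Hessian is $\E_{G^-}\nabla^2\Psi$. Moreover
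\[
\nabla\Psi(y)=\E[\psi(y+sz)z]/s,\qquad\nabla^2\Psi(y)=\E[\psi(y+sz)(zz^\top-I)]/s^2 .
\]
By Bessel's inequality these have Euclidean and Frobenius norm $O(B)$. Averaging over $O(d^2)$ draws of $z$ gives unbiased estimates of them with second moment $O(B^2)$.

Suppose first that we could sample from $G^-$ and $G$. Average these estimates over $N$ draws $y\sim G^-$, obtaining a vector $u$ and a matrix $H$. Let $\bar x$ be the mean of $N$ draws from $G$, and put $q_0(x)=\langle u,x\rangle+\frac12(x-\bar x)^\top H(x-\bar x)$. The errors of $u$ and $H$, and the vector $H(\bar x-\mu)$, all have second moment $\poly(B)/N$. By Fact~\ref{fact:quad}, $\E\Var_G(q_0-\Pi_G\psi)\le\poly(B)/N$. Obtain $q$ by adding to $q_0$ the mean of $\psi-q_0$ over $N$ fresh draws from $G$. For $N=\poly(B/\xi)$, this succeeds with probability at least $1/2$.

The algorithm does the same with $\gamma^-,\gamma$ in place of $G^-,G$. The divergence of the ideal experiment from the real one is $O(NB)$. If the real one succeeds with probability $p$, data processing gives $\frac12\log(1/p)-\log2\le O(NB)$.
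\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
If $e$ exceeds a small absolute constant, $b=0$ suffices. Otherwise we maintain a quadratic $r$ and a number $v$ with $\|\log a-r\|_G\le v$. By Lemma~\ref{lem:fisher}(a), we can start from $r=\log\gamma$ and $v=\poly(k,L)$.

Suppose $v\ge8\sqrt e$. Let $[\cdot]$ denote clipping to $[-72,72]$. Put $q^*=(\log a-r)/v$ and $\psi=[(\log\hat M-r)/v]$. Then
\[
\|q^*-[q^*]\|_G\le\|q^*\|_{L^4(G)}^2/72\le1/8,\qquad
\|\psi-[q^*]\|_G\le\max\{144,1/v\}\sqrt e\le1/8 .
\]
So $\|\Pi_G\psi-q^*\|_G\le1/4$. Lemma~\ref{lem:proj} guesses $q$ with $\|q-q^*\|_G\le1/2$, and we replace $(r,v)$ by $(r+vq,v/2)$.

We guess the number of steps, which is $O(L)$, after which $v^2\le64e+\nu$ for the first time. By Fact~\ref{fact:quad}, $b=e^r$ is integrable, hence a weighted Gaussian, and $\sH(a,b)=w\|e^{(r-\log a)/2}-1\|_G^2=O(wv^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fit}]
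We run the Frank--Wolfe method on $\E_Z\log\hat g$. Start from the average $g_0$ of $p^2\gamma_i$ over orthonormal bases of all the $\cP_i$. It is positive, and $g\le Ng_0$ for all $g\in\mathcal C$ by Cauchy--Schwarz. So the objective can increase by at most $\log N$.

Maximizing $\E_Z[g/\hat g]$ over $\mathcal C$ is an eigenvector computation. If the maximum exceeds $1+\xi$, mix the maximizer with $\hat g$ to get $g$ such that $u=g/\hat g$ has $\E_Zu=1+\xi$. Then $\E_Z(u-1)^2\le4|Z|$. Replace $\hat g$ by $(1-s)\hat g+sg$, where $s=\xi/(8|Z|)$. Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$, the objective increases by at least $\xi^2/(16|Z|)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Let $\phi=\phi_{g,g'}$, $h=\sH(M,g)$ and $\Delta=\int(g-g')^2/(g+g')$. Then $\Delta\ge\sH(g,g')\ge\frac12\sH(M,g')-h$. Also $\int g\phi=\Delta/2$ and $\int g\phi^2\le\Delta$. Write $M-g=(\sqrt M-\sqrt g)^2+2(\sqrt M-\sqrt g)\sqrt g$. By Cauchy--Schwarz,
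\[
\E_M\phi\ge\Delta/2-h-2\sqrt{h\Delta}\ge\Delta/4-5h\ge\tfrac18\sH(M,g')-6h.\qedhere
\]
\end{proof}

\section{Statistical Query Lower Bound}

We prove Theorem~\ref{thm:sq}. Let $\varphi$ be the standard Gaussian density on $\R$, and put $\eps_0=1/(100C)$ and $R=\sqrt{\log(1/\eta)}$. Taking $c$ small makes $R$ as large as we need.

\begin{lemma}[Moment Matching]\label{lem:moments}
There are $W\in[10\eta,1]$ and distributions $M_0,A_0$ on $\R$ with the following properties. $M_0$ is a mixture of $k$ components, each a point mass or $\varphi$, with weights at most $1-W/2$. $A_0$ has finitely many atoms and otherwise has density at most $2\varphi$. It matches the first $m$ moments of $\varphi$, and $d_{TV}(A_0,M_0)\le2\eps_0W$.
\end{lemma}

\begin{proof}
\textbf{The case $k\ge R$.} Take $W=1$. Let $A_0$ be the Gauss--Hermite quadrature with $N=m+2$ nodes, which matches $2N-1$ moments. Its nodes are the zeros of a solution of $u''+(N+\frac12-\frac{x^2}4)u=0$. By Sturm comparison they are at least $\pi/\sqrt{N+1/2}$ apart. By Chebyshev's inequality, all but $\eps_0$ of the mass lies in $[-\eps_0^{-1/2},\eps_0^{-1/2}]$. This interval contains $O(\sqrt{N/\eps_0})\le\eps_0k$ nodes. Round their weights down to multiples of $1/k$ and place the leftover mass at $0$. The result $M_0$ is an equal-weight mixture of $k$ point masses, with repetitions.

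\textbf{The case $k<R$.} Take $W=10\eta$, and note that $m\le2ckR\le2cR^2$. Let $z\sim\varphi$. Choose a quantizer $Q$ with $k-1$ values in $[-R/2,R/2]$ such that $\E[|z-Q(z)|;\,|z|\le R/2]=O(1/k)$. A grid with spacing $O(2^{|x|}/k)$ near $x$ will do.

Let $\deg p\le m$ and $\max_{[-R,R]}|p|=1$. Bernstein's inequality gives $|p'|\le2m/R$ on $[-R/2,R/2]$. For $|x|\ge R/2$, the Chebyshev growth bound gives $|p(x)|\le(2|x|/R)^m\le e^{8cx^2}$. Therefore
\[
|\E p(z)-\E p(Q(z))|\le O(c)+e^{-\Omega(R^2)}\le\eps_0/2 .
\]
Let $\mathcal S$ be the set of functions $S$ on $[-R,R]$ with $\int|S|\le\eps_0$ and $|S|\le\varphi(R)/2W$. The last bound is $\Omega(e^{R^2/2})$. By the Markov brothers' inequality, $|p|\ge1/2$ on a subinterval of length $R/(2m^2)$. So some $S\in\mathcal S$ has $\int pS\ge\eps_0/2$.

The moment vectors of $\mathcal S$ form a compact convex set. By the separating hyperplane theorem, a single $S\in\mathcal S$ has $\int pS=\E p(z)-\E p(Q(z))$ for all $p$ of degree at most $m$. Take $M_0=(1-W)\varphi+W\,\mathrm{law}(Q(z))$ and $A_0=M_0+WS$. This $A_0$ is nonnegative, because $W|S|\le\varphi/2$.
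\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Replace the $i$th point mass of $M_0$, located at $z_i$, by $\cN(z_i+i\zeta,\zeta^4)$, obtaining a Gaussian mixture $M_1$. Replace each atom of $A_0$ by the mixture used at the same location in $M_0$, or by a Gaussian of variance $\zeta^4$ if there is none. This does not increase the TV distance. As $\zeta\to0$, both $\opt(M_1)$ and the errors in the moments tend to $0$.

We correct the moments by mixing in, with weight $\eps_0W$, the function $\varphi+p\1_{[-1,1]}$ for a suitable polynomial $p$ of degree at most $m$. This $p$ depends linearly on the errors, so the function is a density for small $\zeta$. We get a density $A$ with finite $\chi^2$-divergence from $\varphi$ that matches $m$ moments. It satisfies $d_{TV}(A,M_1)\le\eps:=3\eps_0W$, and $\opt(M_1)\le\eps_0W$. So $C(\eps+\opt)+\eta\le0.14W$.

For a density $B$ on $\R$ and a unit vector $v$, let $B_v$ be the distribution that is $B$ along $v$ and standard Gaussian on $v^\perp$. Let $\gamma=\cN(0,I_d)$. By \cite[Lemma 3.4]{DKS17}, if $B$ matches $l\ge0$ moments of $\varphi$, then
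\[
|\E_\gamma[(B_v/\gamma-1)(B_{v'}/\gamma-1)]|\le|\langle v,v'\rangle|^{l+1}\chi^2(B\|\varphi).
\]
Choose at random a set of $2^{\Omega(\sqrt d)}$ unit vectors with pairwise inner products at most $d^{-1/4}$ in absolute value. Suppose $|\psi|\le1$, and $N$ of these vectors have $|\E_{B_v}\psi-\E_\gamma\psi|>t$. Summing with signs and applying Cauchy--Schwarz gives $N^2t^2\le(N+N^2d^{-(l+1)/4})\chi^2$. Hence
\begin{equation}\label{eq:sq}
N\le2\chi^2/t^2\qquad\text{whenever }t^2\ge2d^{-(l+1)/4}\chi^2 .
\end{equation}

The hard instance is the mixture $(M_1)_v$, observed through $A_v$, for a uniformly random $v$ from the set. Fix the coins of an algorithm that makes at most $2^{d^{1/3}}$ queries, each of tolerance at least $d^{-m/10}$. Answer every query by its expectation under $\gamma$. By \eqref{eq:sq} with $B=A$, these answers are valid for a $1-o(1)$ fraction of the vectors $v$. They lead to one fixed classifier.

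Now apply \eqref{eq:sq} with $l=0$ to the components of $M_1$ and the indicators of the classes. For all but a number of $v$ that does not depend on $d$, every component gives every class the same probability as $\gamma$ does, up to $W/10$. Under any relabeling, the accuracy is then at most $\max_iw_i+W/10$. So the error is at least $0.4W>C(\eps+\opt)+\eta$, and the algorithm succeeds with probability $o(1)$.
\end{proof}

\begin{thebibliography}{DHKK20}\small
\bibitem[AB99]{AB99} M.~Anthony and P.~Bartlett. \emph{Neural Network Learning: Theoretical Foundations}. Cambridge University Press, 1999.
\bibitem[ABB$^+$24]{ABB24} P.~Anderson, M.~Bafna, R.-D.~Buhai, P.~Kothari and D.~Steurer. Dimension reduction via sum-of-squares and improved clustering algorithms for non-spherical mixtures. arXiv:2411.12438.
\bibitem[BBS17]{BBS17} Y.~Baraud, L.~Birg\'e and M.~Sart. A new method for estimation and model selection: $\rho$-estimation. \emph{Invent.\ Math.}, 2017.
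\bibitem[BDJ$^+$20]{BDJ20} A.~Bakshi, I.~Diakonikolas, H.~Jia, D.~Kane, P.~Kothari and S.~Vempala. Robustly learning mixtures of $k$ arbitrary Gaussians. arXiv:2012.02119; \emph{J.~ACM} 73(3), 2026.
\bibitem[BK20]{BK20} A.~Bakshi and P.~Kothari. Outlier-robust clustering of non-spherical mixtures. arXiv:2005.02970.
\bibitem[BRST21]{BRST21} J.~Bruna, O.~Regev, M.~J.~Song and Y.~Tang. Continuous LWE. STOC 2021.
\bibitem[DBT$^+$24]{DBT24} D.~Dmitriev, R.-D.~Buhai, S.~Tiegel, A.~Wolters, G.~Novikov, A.~Sanyal, D.~Steurer and F.~Yang. Robust mixture learning when outliers overwhelm small groups. arXiv:2407.15792.
\bibitem[DHKK20]{DHKK20} I.~Diakonikolas, S.~Hopkins, D.~Kane and S.~Karmalkar. Robustly learning any clusterable mixture of Gaussians. arXiv:2005.06417.
\bibitem[DKK$^+$16]{DKK16} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li, A.~Moitra and A.~Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
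\bibitem[DKK$^+$23]{DKK23} I.~Diakonikolas, D.~Kane, V.~Kontonis, C.~Tzamos and N.~Zarifis. Agnostically learning multi-index models with queries. arXiv:2312.16616.
\bibitem[DKL$^+$23]{DKL23} I.~Diakonikolas, D.~Kane, J.~Lee, A.~Pensia and T.~Pittas. A spectral algorithm for list-decodable covariance estimation in relative Frobenius norm. arXiv:2305.00966.
\bibitem[DKS17]{DKS17} I.~Diakonikolas, D.~Kane and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017; arXiv:1611.03473.
\bibitem[EI20]{EI20} A.~Eskenazis and P.~Ivanisvili. Dimension independent Bernstein--Markov inequalities in Gauss space. \emph{J.~Approx.\ Theory}, 2020.
\bibitem[GH10]{GH10} M.~Gutmann and A.~Hyv\"arinen. Noise-contrastive estimation: a new estimation principle for unnormalized statistical models. AISTATS 2010.
\bibitem[IK22]{IK22} M.~Ivkov and P.~Kothari. List-decodable covariance estimation. arXiv:2206.10942.
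\bibitem[Kan11]{Kan11} D.~Kane. The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. \emph{Comput.\ Complexity}, 2011.
\bibitem[LM21]{LM21} A.~Liu and A.~Moitra. Settling the robust learnability of mixtures of Gaussians. arXiv:2011.03622.
\bibitem[LM22]{LM22} A.~Liu and A.~Moitra. Learning GMMs with nearly optimal robustness guarantees. arXiv:2104.09665.
\bibitem[LRV16]{LRV16} K.~Lai, A.~Rao and S.~Vempala. Agnostic estimation of mean and covariance. FOCS 2016.
\bibitem[PSD26]{PSD26} Learning Gaussian mixture models using PSD density fitting. arXiv:2612.38154.
\bibitem[RC21]{RC21} A.~Rudi and C.~Ciliberto. PSD representations for effective probability models. NeurIPS 2021.
\bibitem[ZM23]{ZM23} H.~Zhang and M.~Meila. The parametric stability of well-separated spherical Gaussian mixtures. arXiv:2302.00242.
\end{thebibliography}
\end{document}
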